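\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}

\def\R{\mathbb R}
\def\CP{\mathbb{CP}}
\def\As{\mathsf A}
\def\kf{\mathfrak k}
\def\la{\lambda}
\def\om{\omega}
\def\vr{\varrho}
\def\ep{\epsilon}
\def\p{\partial}
\def\n{\nabla}
\def\U{\mathcal U}
\def\T{\mathcal T}
\def\Y{\mathcal Y}
\def\M{\mathcal M}
\def\lrc{\lrcorner\,}
\numberwithin{equation}{section}

\begin{document}

\title{Non-uniqueness of the limit for the Yang-Mills heat equation
in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
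\maketitle

\begin{abstract}
A solution of the Yang-Mills heat equation over a closed four-manifold exists
for all time and has an Uhlenbeck limit along some sequence of times. It will be
shown that the limit can depend on the sequence. For a suitable smooth metric on
$\CP^2\#\overline{\CP^2}$ there is an $SU(2)$ solution whose energy concentrates
at a single moving point, and this point accumulates on a whole circle. For the
same metric a smooth component of the instanton moduli space has infinite $L^2$
diameter, contrary to a conjecture of Groisser, Parker and Donaldson, and the
critical values of the energy accumulate at its minimum. The solution is
constructed by adapting Gross's infinitesimal ZDS procedure to a moving
instanton.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented Riemannian four-manifold and let $P$ be a principal
bundle over $M$ with compact structure group. A time dependent connection $A(t)$
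on $P$, with curvature $F_A$, solves the Yang-Mills heat equation if
\begin{equation}
\p A/\p t=-d_A^*F_A .                                        \label{ymh}
\end{equation}
This is the gradient flow of the energy $\frac12\|F_A\|_2^2$. Struwe \cite{St}
constructed local solutions and Waldron \cite{W19} proved that smooth solutions
exist for all time. Every sequence $t_i\to\infty$ has a subsequence along which
$A(t_i)$ converges, up to gauge and away from finitely many points, to a
Yang-Mills connection, while some energy may concentrate at these points
\cite{Sc,W19}. The limiting connection together with the weighted points is
called an Uhlenbeck limit. The basic question about the long time behavior of
\eqref{ymh} is whether this limit is independent of the sequence.

The answer is affirmative in several situations. In dimensions two and three
R{\aa}de \cite{Ra} proved convergence for every smooth metric. His method, the
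{\L}ojasiewicz-Simon inequality, applies in dimension four when no energy
concentrates \cite{F14}. For integrable connections over a K\"ahler surface,
Daskalopoulos and Wentworth \cite{DW1,DW2} determined both the limiting
connection and the points from the initial data. Waldron \cite{W16} proved
convergence when a limit is anti-self-dual and unobstructed. Recent work gives
convergence on ALE spaces under suitable hypotheses \cite{DaW}, excludes
concentration in an $SO(4)$ equivariant setting \cite{Tr}, and settles the
different question of uniqueness of weak solutions for given initial data
\cite{CH}. We know of no earlier example in which the limit depends on the
sequence. For the harmonic map flow Topping \cite{To} obtained such examples
from a non-analytic target. That source of examples is not available here,
because the energy is a polynomial in $A$.

The purpose of this paper is to show that the answer is negative in general. The
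mechanism is that a concentrated instanton samples the metric near one point
only, so that the effective energy of such instantons need be no more analytic
than the metric is. Suppose that the self-dual harmonic forms on $M$ are the
multiples of one form $\om$. Taubes \cite{Ta} and Donaldson \cite{Do86} showed
that the leading obstruction to attaching an instanton of scale $\la$ to the
trivial connection at a point $x$ is $\la^2\om(x)$. We will arrange that, along
a surface, $\om$ is described by one arbitrarily prescribed small smooth
function $f$, and that the next term of the obstruction does not vanish. The
energy in excess of the minimum is then proportional, to leading order, to
\begin{equation}
\big(\la^2f(x)-\la^4k(x)\big)^2,\qquad k>0 .                  \label{model}
\end{equation}
This function has a ridge at $\la^2=f/2k$. Along the ridge its gradient flow
follows the gradient lines of $f$, and these can be made to spiral toward a
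circle, as in the classical finite dimensional examples \cite{PM}.

The zero set of \eqref{model} bears on a second problem. Groisser and Parker
\cite{GP1,GP2} and Donaldson \cite{Do89} conjectured that the moduli space of
anti-self-dual connections over a closed Riemannian four-manifold has finite
volume and diameter in its $L^2$ metric; see \cite{F95} for this formulation.
Feehan \cite{F95} proved the conjecture for generic metrics on simply connected
manifolds, when the group is $SU(2)$ or $SO(3)$ and $b^+=0$, and when the group
is $SO(3)$ and $w_2(P)\ne0$. We will see that the assertion about the diameter
is false for general smooth metrics.

To pass from \eqref{model} to \eqref{ymh} one has to follow a solution, for all
time, near a family of connections that are almost reducible. The Green operator
needed to project onto horizontal vectors then has norm of order $\la^{-2}$.
Gross \cite{G} met a related difficulty for the variational equation in three
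dimensions. He avoided Green operators by an infinitesimal form of the procedure
of Zwanziger \cite{Z}, Donaldson \cite{Do85} and Sadun \cite{Sa}. In this
infinitesimal ZDS procedure one solves a strictly parabolic, augmented equation
for a variation $w$. One controls the failure $\psi=d_A^*w$ of horizontality by
the heat equation that $\psi$ itself satisfies, and removes its effect by a
vertical term obtained by integration in time. We use these three steps, with
$w$ the deviation of the solution from a moving approximate instanton. The
modulation of parameters and the shooting argument that accompany them are
familiar from the construction of concentrating solutions of other equations;
compare \cite{RS}.

\section{Statement of results}

\subsection{Limits, instantons and critical values}

\begin{notation}{\rm
From now on $M=\CP^2\#\overline{\CP^2}$. This manifold is simply connected and
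has $b^+=1$. $P$ is the $SU(2)$ bundle with $c_2=1$. The Lie algebra $\kf$ has
an orthonormal basis $e_1,e_2,e_3$ with $[e_1,e_2]=e_3$ and cyclically. The
self-dual parts of $F_A$ and $d_Ab$ are written $F_A^+$ and $d_A^+b$. Then
\begin{equation}
\|F_A\|_2^2=16\pi^2+2\|F_A^+\|_2^2,\qquad
\Y(A):=d_A^*F_A=2d_A^*F_A^+ .                                 \label{Y}
\end{equation}
We write $(\cdot,\cdot)$ for the $L^2$ inner product, and
$d_A^*b=d^*b+[A\lrc b]$ as in \cite{G}.}
\end{notation}

The following three theorems hold for one and the same $C^\infty$ metric $g$ on
$M$, which will be constructed in Section \ref{secmetric}.

\begin{theorem}\label{thmA} {\rm (Non-uniqueness of the limit)}
There are an embedded circle $Z\subset M$ and a smooth solution $A(t)$,
$0\le t<\infty$, of \eqref{ymh} on $P$ such that the set of weak limit points of
the measures $|F_{A(t)}|^2\,d{\rm vol}$, as $t\to\infty$, is
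\[
\{16\pi^2\delta_x:\ x\in Z\}.
\]
Thus the Uhlenbeck limits of $A(\cdot)$ form a circle.
\end{theorem}

\begin{definition}{\rm
$\M$ denotes the space of connections on $P$ with $F_A^+=0$, modulo gauge
transformations. A point of $\M$ is {\it regular} if it is irreducible and
$d_A^+$ is onto. Near a regular point $\M$ is a manifold of dimension
$8-3(1+b^+)=2$; see \cite{AHS,DK}. The {\it $L^2$ metric} assigns to a tangent
vector the least $L^2$ norm of a 1-form that represents it.}
\end{definition}

\begin{theorem}\label{thmB} {\rm (Infinite diameter)}
$\M$ has a connected component which consists of regular points and has infinite
diameter in the $L^2$ metric.
\end{theorem}

\begin{theorem}\label{thmC} {\rm (No energy gap)}
There are smooth Yang-Mills connections $A_m$ on $P$ with $F_{A_m}^+\neq0$ and
$\|F_{A_m}^+\|_2\to0$. In particular the set of critical values of the energy is
not discrete.
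\end{theorem}

The three theorems will be proved in Section \ref{secmain}.

\begin{remark}{\rm
The metric is neither analytic nor generic, and we make no assertion about
analytic or generic metrics. In Theorem \ref{thmA} the limiting connection is
always the trivial one. It is the concentration point that is not unique. We do
not decide whether $\M$ always has finite volume. Theorem \ref{thmC} shows that
energy gap theorems such as those in \cite{F16,WY} require some hypothesis on
the metric.}
\end{remark}

\subsection{The ZDS procedure along a moving instanton}

In Section \ref{secapprox} we will construct approximate instantons
$\As=\As_p$. They depend on $p=(p_1,p_2,p_3)=(\la,x)$, where $\la$ is a scale
and $x$ is a point of a two dimensional disc in $M$. They come with covariant
derivatives $D_j$ in the parameter directions and with 1-forms $v_1,v_2,v_3$
such that $[D_j,d_\As]=[v_j\wedge\cdot\,]$. There is also an almost parallel
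section $\xi$ of the adjoint bundle. Put $v_0=\la^{-1}d_\As\xi$.

\begin{definition}{\rm
The {\it augmented equation} for a path $p(t)$, a real function $\nu(t)$ and a
$\kf$ valued 1-form $w(t)$ is
\begin{align}
&D_tw+\sum_{j=1}^3p_j'v_j=-\Y(A)-d_A\big(\psi+\nu\la^{-1}\xi\big),
                                                              \label{aug}\\
&(w,v_j)=0,\qquad j=0,1,2,3 .                                 \label{orth}
\end{align}
Here $A=\As_{p(t)}+w$ and $\psi=d_\As^*w$, and $D_t$ is the covariant derivative
along $p(t)$.}
\end{definition}

The part of $\Y(A)+d_A\psi$ that is linear in $w$ is
$(d_\As^*d_\As+d_\As d_\As^*)w+[w\lrc F_\As]$. This is the operator of the
augmented variational equation in \cite{G}.

\begin{proposition}\label{proprec} {\rm (Recovery)}
If $(p,\nu,w)$ is a smooth solution of \eqref{aug}, then a time dependent gauge
transform of $A(t)$ solves \eqref{ymh}.
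\end{proposition}
\begin{proof}
Identify the bundles along $p(t)$ by $D_t$-parallel transport. The left side of
\eqref{aug} is then $A'$. Solve $u'u^{-1}=\psi+\nu\la^{-1}\xi$ with $u(0)=1$.
The connection $A^u=u^{-1}Au+u^{-1}du$ satisfies
$(A^u)'=u^{-1}\big(A'+d_A(u'u^{-1})\big)u=-\Y(A^u)$.
\end{proof}

\section{The metric}\label{secmetric}

\subsection{A self-dual form that vanishes on a surface}

Give $\CP^2$ the Fubini-Study form, scaled so that its square has integral one,
and the involution $[a:b:c]\mapsto[a:-b:-c]$. By the equivariant Darboux theorem
there are coordinates $(u_1,u_2)\in\mathbb C^2$ about $[1:0:0]$ in which the
form is ${\rm Re}(du_1\wedge du_2)$ and the involution is $-1$. They are not
holomorphic for the usual complex structure, but they give the usual
orientation. Blow up the origin in these coordinates. This produces $M$, an
exceptional sphere $\Sigma$, an involution $\sigma$, and, by pulling back, a
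closed invariant 2-form $\om_0$ which is nondegenerate off $\Sigma$.

Use the chart $u_1=z$, $u_2=z\zeta$, and write $\zeta=y^0+iy^1$, $z=y^2+iy^3$.
Let $\U$ be a small polydisc about the origin of this chart. The forms
\[
\theta_1=dy^{01}+dy^{23},\qquad\theta_2=dy^{02}+dy^{31},\qquad
\theta_3=dy^{03}+dy^{12}
\]
are self-dual for the Euclidean metric. In $\U$ we have $\Sigma=\{z=0\}$,
$\sigma(\zeta,z)=(\zeta,-z)$ and
\begin{equation}
\om_0={\rm Re}(z\,dz\wedge d\zeta)=y^3\theta_3-y^2\theta_2 .   \label{om0}
\end{equation}

\begin{definition}{\rm
A pair $(g,\om)$ is {\it admissible} if the metric $g$ and the 2-form $\om$ are
$\sigma$-invariant, $\om$ is closed and self-dual with $\|\om\|_2=1$, and $g$
agrees with the Euclidean metric to infinite order along $\Sigma\cap\U$. By
invariance there is then a function $f$ such that
\begin{equation}
\om(x)=\frac{f(x)}{4\pi^2}\,\theta_1,\qquad x\in\Sigma\cap\U . \label{deff}
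\end{equation}}
\end{definition}

There is an admissible pair $(g,\om_0)$ with $g$ Euclidean on $\U$. Indeed,
choose an invariant metric which is Hermitian near $\Sigma$ and Euclidean on
$\U$. Off $\Sigma$, replace it by the $\om_0$-compatible metric given by polar
decomposition, rescaled to have the same volume form. This changes nothing at
points where $\om_0$ was already self-dual, and $\om_0$ is self-dual for every
Hermitian metric near $\Sigma$.

We let $\sigma$ act on $\kf$ valued forms by pullback together with the
automorphism $(e_1,e_2,e_3)\mapsto(e_1,-e_2,-e_3)$. The word {\it invariant}
will refer to this action.

\subsection{Green forms and the second obstruction}

Fix an admissible pair, a small disc $D\subset\Sigma\cap\U$ about the origin,
and $r_1>0$ such that the balls of radius $3r_1$ about points of $D$ lie in
$\U$. For $x\in D$ let $r=\min(|y-x|,2r_1)$, extended as a constant outside
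$\U$. Let $\kappa\ge0$ be a smooth function of $r$ which is one for $r\le r_1$
and zero for $r$ near $2r_1$. With the Euclidean gradient, put
\[
h=\kappa r^{-2},\qquad G_0=\sum_a(\iota_{\n h}\theta_a)\,e_a .
\]
For the Euclidean metric and any function $h$, the self-dual parts of
$d\iota_{\n h}\theta_a$, of $dh\wedge\iota_{\n h}\theta_a$ and of the $e_a$
component of $\frac12[G_0\wedge G_0]$ are respectively
\begin{equation}
\tfrac12(\Delta h)\theta_a,\qquad\tfrac12|\n h|^2\theta_a,\qquad
\tfrac12|\n h|^2\theta_a .                                    \label{thooft}
\end{equation}

\begin{lemma}\label{lemgreen} {\rm (Green forms)}
There is a smooth invariant $\kf$ valued 1-form $H$, depending smoothly on $x$,
such that $H(x)=0$ and $G=G_0+H$ satisfies
\begin{equation}
d^+G=f(x)\,\om\,e_1\quad\text{on }M\setminus\{x\}.             \label{dG}
\end{equation}
For every smooth closed 2-form $\beta$,
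\begin{equation}
\lim_{\delta\downarrow0}\int_{r>\delta}\beta\wedge dG^a
=2\pi^2\langle\theta_a,\beta(x)\rangle .                       \label{stokes}
\end{equation}
The form $\Theta=\big(\frac12[G\wedge G]-dh\wedge G\big)^+$ satisfies
$|\Theta|\le Cr^{-2}$ and $|\p_x\Theta|\le Cr^{-3}$, and
\begin{equation}
k(x):=-\int_M\om\wedge\big(G^2\wedge G^3-dh\wedge G^1\big)
=-(\Theta,\om e_1)                                            \label{defk}
\end{equation}
is a smooth function of $x$. It depends continuously on the pair $(g,\om)$ in
the $C^\infty$ topology.
\end{lemma}
\begin{proof}
Near $x$ we have $G_0^a=-2r^{-4}\iota_{y-x}\theta_a$, and
$d\iota_{y-x}\theta_a=2\theta_a$. Two applications of Stokes' theorem give
\eqref{stokes} for $G_0$ plus any smooth form. Since $r^{-2}$ is harmonic and
$g$ is Euclidean to infinite order along $\Sigma\cap\U$, the form $d^+G_0$
extends smoothly across $x$, jointly in $x$ and $y$. By \eqref{stokes} and
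\eqref{deff} its projection on the self-dual harmonic forms is $f(x)\om e_1$.
Hodge theory gives a unique coclosed solution $H$ of \eqref{dG}, and it is
invariant. Subtract $d(\kappa\ell)$ from it, where $\ell$ is linear in $y-x$
with $d\ell=H(x)$.

By \eqref{thooft} the terms of $\Theta$ that do not contain $H$ cancel, up to a
smooth form. The bounds follow because $|H|\le Cr$ and $|G_0|+|dh|\le Cr^{-3}$.
In the variable $y-x$, all $x$ derivatives of the integrand in \eqref{defk} are
$O(r^{-2})$ near $x$. This gives the remaining assertions.
\end{proof}

\begin{lemma}\label{lemk}
There is an admissible pair $(g_0,\om_0)$, with $g_0$ Euclidean in a
neighborhood of $\Sigma\cap\U$, for which $k(0)\ne0$.
\end{lemma}
\begin{proof}
Start with the pair constructed above and take $x=0$. Here $f=0$, so each $dG^a$
is anti-self-dual. Let $m:\Lambda^-\to\Lambda^+$ be an invariant bundle map,
supported away from $\Sigma$, whose values are orthogonal to $\om_0$. Let $g_t$
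be the metric, with unchanged volume form, whose anti-self-dual forms are the
graph of $tm$. Then $(g_t,\om_0)$ is admissible for small $t$. It suffices to
choose $m$ so that the derivative $\dot k$ at $t=0$ is not zero.

The derivative $\dot G$ is smooth and $d^+\dot G^a=m(dG^a)$. In particular
$\om_0\wedge d\dot G^1=0$, so that $\int\om_0\wedge dh\wedge\dot G^1=0$. For
$b=2,3$ the 3-form $\om_0\wedge G^b$ is closed off $x$ and is $O(r^{-2})$. It is
therefore closed as a current. Since $H^3(M;\R)=0$, Hodge theory gives a
self-dual current $\tau^b$, smooth off $x$, with $d\tau^b=\om_0\wedge G^b$. By
averaging we may assume that $\sigma^*\tau^b=-\tau^b$. Integration by parts in
\eqref{defk} now gives
\[
\dot k=\int_M\Big(\langle m(dG^3),\tau^2\rangle
-\langle m(dG^2),\tau^3\rangle\Big).
\]

Near $x$ the forms $dG_0^a$ are an orthogonal frame of $\Lambda^-$ of size
$r^{-4}$. Hence $dG^2$ and $dG^3$ are linearly independent there. Suppose that
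$\tau^2=\varphi\,\om_0$ on an open set near $x$ and off $\Sigma$. Then
$(d\varphi-G^2)\wedge\om_0=0$. Since $\om_0$ is nondegenerate there, we would
have $G^2=d\varphi$ and $dG^2=0$, which is false. So at some point
$y\notin\Sigma$ near $x$ the component $\tau^\perp$ of $\tau^2$ orthogonal to
$\om_0$ is not zero. Choose an invariant $m$, supported near $y$ and $\sigma y$,
with $m(dG^2)=0$ and with $m(dG^3)$ a nonnegative multiple of $\tau^\perp$ that
is not zero at $y$. Then $\dot k>0$.
\end{proof}

Replacing $\om_0$ by $-\om_0$ changes the sign of $k$. After doing this if
necessary, and shrinking $D$, we may assume that $k>0$ on $\overline D$.

\subsection{Prescribing the form on the surface}

\begin{lemma}\label{lemf}
Let $f_0\in C_c^\infty(D)$. For small $\ep>0$ there is an admissible pair
$(g_\ep,\om_\ep)$ with $f=\ep f_0$ on $D$. These pairs converge to
$(g_0,\om_0)$ in $C^\infty$ as $\ep\to0$.
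\end{lemma}
\begin{proof}
Choose $\varphi_0\in C_c^\infty(\Sigma\cap\U)$ with
$\Delta\varphi_0=f_0/4\pi^2$ on $D$. By Borel's theorem there is a smooth
function $\varphi$, invariant under rotations of $z$ and compactly supported in
the region where $g_0$ is Euclidean, whose Taylor series in $z$ is
\[
\sum_{j\ge0}\frac{(-1)^j|z|^{2j}}{4^j(j!)^2}\,\Delta^j\varphi_0(\zeta).
\]
Then $\Delta\varphi$ vanishes to infinite order on $\Sigma$. Let
$\bar\theta=dy^{01}-dy^{23}$ and put
$\om_\ep=\om_0+\ep\,d\iota_{\n\varphi}\bar\theta$. For the metric $g_0$ we have
$\om_\ep^-=\frac\ep2(\Delta\varphi)\bar\theta$. On $\Sigma\cap\U$ we have
$\om_\ep=\ep(\Delta\varphi_0)\theta_1$. The $\theta_2$ and $\theta_3$ components
of $\om_\ep-\om_0$ are $O(\ep|z|)$, so $|\om_\ep^+|\ge|z|$ on the support of
$\varphi$ by \eqref{om0}. It follows that
\[
\beta\mapsto|\om_\ep^+|^{-2}\langle\om_\ep^+,\beta\rangle\,\om_\ep^-
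\]
extends to a smooth invariant map $\Lambda^+\to\Lambda^-$. This map vanishes to
infinite order on $\Sigma$ and tends to zero in $C^\infty$ with $\ep$. Let
$g_\ep$ have the volume form of $g_0$ and have the graph of this map as its
bundle of self-dual forms. The graph contains $\om_\ep$, and
$\int\om_\ep\wedge\om_\ep=\int\om_0\wedge\om_0=1$.
\end{proof}

\begin{notation}\label{notf}{\rm (Choice of $f_0$)
Choose three annuli $N_j=\{R_j<|\zeta|<R_j+\delta\}$, with $R_j>0$, whose
closures are disjoint and lie in $D$. On $N_j$ write $q=1/(|\zeta|-R_j)$ and
$\vartheta=\arg\zeta$. Put
\[
\Phi_1=q+5\sin(q-\vartheta),\qquad\Phi_3=q+5\sin q .
\]
Let $\kappa_j>0$ be a smooth radial function on $N_j$ which is one on the inner
half $\Omega_j$ of $N_j$ and vanishes to infinite order at the outer boundary.
Define
\[
f_0=\kappa_j\exp(-e^{\Phi_j})\ \text{ on }N_j\ (j=1,3),\qquad
f_0=\kappa_2\,e^{-q}\sin(q-\vartheta)\ \text{ on }N_2,
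\]
and $f_0=0$ elsewhere. This function is smooth. The metric of Theorems
\ref{thmA}, \ref{thmB} and \ref{thmC} is $g=g_\ep$ for a sufficiently small
$\ep$. We write $\om=\om_\ep$ and $f=\ep f_0$. The function $k$ of this pair
lies between two positive constants on $D$, uniformly in $\ep$.}
\end{notation}

\section{The approximate instantons}\label{secapprox}

\subsection{Pointwise identities and bounds}

\begin{notation}{\rm
For $p=(\la,x)$ put $\chi=(1+\la^2h)^{-1}$ and define, on $M\setminus\{x\}$,
\begin{equation}
\As=\la^2\chi G,\qquad\xi_a=\chi e_a,\qquad\eta_a=\om\,\xi_a .  \label{defA}
\end{equation}
We abbreviate $\xi=\xi_1$ and $\eta=\eta_1$. Further, put
\[
s=\la^2k(x)/f(x),\qquad\Psi_0=\la^2f(x)-\la^4k(x)=\la^2f(x)(1-s).
\]
All estimates will be made on the set
\[
\T=\{p:\ f(x)>0,\ 1/8<s<8\}.
\]
On $\T$ the number $\la^2$ is comparable to $f(x)$, so $\la$ is small when $\ep$
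is. Constants are independent of $p\in\T$ and of small $\ep$. We write
$\vr=(r^2+\la^2)^{1/2}$ and $L=|\log\la|$. The symbol $\lesssim$ denotes an
inequality up to a factor $CL^C$.}
\end{notation}

Taking $h=r^{-2}$ and $G=G_0$ on $\R^4$ in \eqref{defA} gives a connection
$\bar A$ which is anti-self-dual by \eqref{thooft}. It is the basic instanton in
't~Hooft's singular gauge \cite{JNR}. It becomes smooth after a gauge
transformation $u$ which is homogeneous of degree zero in $y-x$ and for which
$r^2{\rm Ad}\,u$ is a quadratic polynomial. Near $x$ we have
$\chi=r^2/\vr^2$. Hence $\xi_a$, $\eta_a$ and $\As-\bar A=\la^2\chi H$ are smooth
in the new gauge. Thus $\As$ is a smooth invariant connection on a bundle
isomorphic to $P$, and the action of $\sigma$ extends to this bundle.

Let $Y_1=0$. Let $Y_2,Y_3$ be invariant vector fields equal to
$\p/\p y^0,\p/\p y^1$ on all the balls $\{r<2r_1\}$. With $\p_j=\p/\p p_j$ define
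\begin{equation}
D_j=\p_j-[\iota_{Y_j}\As,\cdot\,],\qquad
v_j=\p_j\As+d_\As(\iota_{Y_j}\As)
=(\p_j+\mathcal L_{Y_j})\As-\iota_{Y_j}F_\As                    \label{defv}
\end{equation}
for $j=1,2,3$. The operators $D_j$ and $d_\As$ form a connection over the product
of the parameter space with $M$. Near $y=x$, in the coordinates $(p,y-x)$, this
connection has no components in the parameter directions, so it is smooth in the
new gauge. In particular $d_\As^+v_j=D_jF_\As^+$.

\begin{lemma}\label{lembounds}
We have the identity
\begin{equation}
F_\As^+=\la^2f(x)\,\eta+\la^4\chi^2\Theta .                     \label{Fplus}
\end{equation}
For $p\in\T$ the following hold.

{\rm (a)} $|F_\As|\le C\la^2\vr^{-4}$, $\ |F_\As^+|\le C\la^4\vr^{-2}$,
$\ |\eta_a|\le C\vr$, $\ |d_\As^*\eta_a|\le C\la^2\vr^{-2}$ and
$|D_j\eta|\le C\la\vr^{-1}$.

{\rm (b)} For $0\le j\le3$ we have
$|v_j|+\vr|\n^\As v_j|\le C\la\vr^{-3}$, $\ |D_iv_j|\le C\vr^{-3}$ and
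$|d_\As^*v_j|+|d_\As^+v_j|\le C\la$. There are constants $\gamma_j>0$, with
$\gamma_2=\gamma_3$, such that $(v_i,v_j)=\gamma_j\delta_{ij}+O(\la^2)$.

{\rm (c)} $\|\eta\|_2^2=1+O(\la^2)$ and $(F_\As^+,\eta)=\Psi_0+O(\la^6)$.
Moreover
\begin{align}
&|d_\As^+v_j|\le C\la^3\vr^{-2}\quad(j=0,1),\qquad
|d_\As^+v_j-\la^2(\p_jf)\eta|\le C\la^4\vr^{-3}\quad(j=2,3),   \label{dv}\\
&(d_\As^+v_0,\eta)=0,\qquad
(d_\As^+v_1,\eta)=2\la f(1-2s)+O(\la^5).                       \label{dveta}
\end{align}
\end{lemma}
\begin{proof}
Since $d\chi=-\la^2\chi^2dh$, we have
\begin{equation}
F_\As=\la^2\chi\,dG+\la^4\chi^2\big(\tfrac12[G\wedge G]-dh\wedge G\big),
\qquad d_\As\xi_a=\la^2\chi^2\big([G,e_a]-dh\,e_a\big).          \label{FA}
\end{equation}
The first identity and \eqref{dG} give \eqref{Fplus}. On $\T$ we have
$|\om|\le C(r+f(x))\le C\vr$. Also $\chi\le Cr^2\vr^{-2}$ and
$d_\As\eta_a=\om\wedge d_\As\xi_a$. These facts give all of (a) except the bound
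on $F_\As$.

For $r\ge r_1$, that bound and the pointwise bounds in (b) are immediate. For
$r\le r_1$ we compare with $\bar A$, whose curvature has norm
$\sqrt{96}\,\la^2\vr^{-4}$. Because $H$ vanishes at $x$ for every $x$, the form
$b=\As-\bar A$ satisfies
\[
|(\n^{\bar A})^ib|\le C_i\la^2\vr^{1-i}.
\]
The same bounds are preserved by the operators $\la\p_\la$ and
$\p_j+\mathcal L_{Y_j}$ for $j=2,3$. This gives the bound on $F_\As$. Let
$\bar v_j$ be the Euclidean counterpart of $v_j$. From \eqref{defv} and
\eqref{FA} we obtain
\begin{equation}
|v_j-\bar v_j|+\vr\,|\n^{\bar A}(v_j-\bar v_j)|\le C\la\vr,      \label{vbar}
\end{equation}
and a parameter derivative costs at most a factor $C/\la$.

The forms $\bar v_1,\bar v_2,\bar v_3$ are the dilation mode and two translation
modes of the instanton, and $\bar v_0=\la^{-1}d_{\bar A}(\chi e_1)$, where
$\chi e_1$ is $\bar A$-harmonic. All four are annihilated by $d_{\bar A}^*$ and
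$d_{\bar A}^+$. They obey the first two bounds in (b) by scaling, and their
$L^2$ norms are positive and independent of $\la$. They are mutually orthogonal.
For $\bar v_0$ and $\bar v_1$ this follows by integration by parts, since
$\bar v_1$ is coclosed and has no radial component. These two are orthogonal to
the translation modes by parity. Finally
$\langle\iota_XF,\iota_YF\rangle=\frac12|F|^2\langle X,Y\rangle$ for
anti-self-dual $F$. Part (b) now follows from \eqref{vbar} and the fact that $g$
differs from the Euclidean metric by $O(r^N)$, with derivatives, for every $N$.

For (c) use $0\le1-\chi\le C\la^2\vr^{-2}$. This gives
$\int(1-\chi)(|\om|^2+|\Theta||\om|)\le C\la^2$, and the first two assertions
follow from \eqref{Fplus} and \eqref{defk}. Next,
$d_\As^+v_0=\la^{-1}[F_\As^+,\xi]$ is pointwise orthogonal to $\eta$.
Differentiation of \eqref{Fplus} gives
\[
d_\As^+v_1=2\la\big(f\chi\eta+2\la^2\chi^3\Theta\big),\qquad
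d_\As^+v_j=\la^2(\p_jf)\eta+\la^2fD_j\eta+\la^4D_j(\chi^2\Theta)
\]
for $j=2,3$. Here $|D_j(\chi^2\Theta)|\le C\vr^{-3}$ by Lemma \ref{lemgreen}.
This proves \eqref{dv} and \eqref{dveta}.
\end{proof}

\subsection{Estimates for the linearized operator}

\begin{notation}{\rm
We use the gauge invariant norm
$\|b\|_{H_1}^2=\|\n^\As b\|_2^2+\|b\|_2^2$. By the inequalities of Kato and
Sobolev, $\|b\|_4\le C\|b\|_{H_1}$ with $C$ independent of $\As$. The orthogonal
projection onto $\eta^\perp$ is denoted by $\Pi$. Lemma \ref{lembounds} gives
\begin{equation}
\|v_j\|_4\le C\la^{-1},\quad\|v_j\|_{4/3}\le C\la L,\quad
\|F_\As^+\|_2\le C\la^4L^{1/2},\quad
\|d_\As^*\eta_a\|_2\le C\la^2L^{1/2}.                          \label{norms}
\end{equation}}
\end{notation}

\begin{lemma}\label{lemgap}
Let $\ep$ be small and $p\in\T$. Let $\psi$ be an invariant 0-form orthogonal to
$\xi$, let $\phi$ be a self-dual form orthogonal to $\eta_1,\eta_2,\eta_3$, and
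let $b$ be an invariant 1-form. Then
\begin{align}
\|\psi\|_{H_1}&\le C\|d_\As\psi\|_2,\qquad
\|\phi\|_{H_1}\le C\|d_\As^*\phi\|_2,                          \label{gap02}\\
\|b\|_{H_1}&\le CL\big(\|d_\As^*b\|_2+\|\Pi d_\As^+b\|_2\big)
+C\la^{-1}\sum_{j=0}^3|(b,v_j)| .                              \label{gap1}
\end{align}
\end{lemma}

An invariant $\phi$ is automatically orthogonal to $\eta_2$ and $\eta_3$.
\medskip

\begin{proof}
We argue by contradiction along a sequence with $\ep\to0$, and therefore
$\la\to0$. We may assume that $x$ converges. In the gauge \eqref{defA} the
connections tend to zero smoothly away from the limit point. A sequence of forms
bounded in $H_1$ is bounded in $L^4$. So a subsequence converges strongly in
$L^2(M)$ and weakly in $H_1$ away from that point. The limit is in $H_1(M)$,
because a point has zero capacity.

Suppose that $\|\phi\|_{H_1}=1$ and $d_\As^*\phi\to0$ in $L^2$. The limit of
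$\phi$ is harmonic and orthogonal to each $\om_0e_a$, so it is zero. The
Weitzenb\"ock formula on self-dual forms involves $F_\As$ only through the
bounded form $F_\As^+$. It therefore gives $\|\phi\|_{H_1}\to0$, a
contradiction. The argument for $\psi$ is the same, since the invariant
constants are the multiples of $e_1$.

Let $\tilde v_j$ be $v_j$ multiplied by a fixed radial cutoff function at scale
$\la$. We claim that
\begin{equation}
\|b\|_{H_1}\le C\big(\|d_\As^*b\|_2+\|d_\As^+b\|_2\big)
\quad\text{if }(b,\tilde v_j)=0\text{ for }0\le j\le3 .         \label{gaploc}
\end{equation}
Suppose that $\|b\|_{H_1}=1$ and that the right side tends to zero. The limit of
$b$ on $M$ is a harmonic 1-form, so $\|b\|_2\to0$. After rescaling by $\la^{-1}$
about $x$, a subsequence also converges weakly to a form
$b_\infty\in L^4(\R^4)$ with $d_{\bar A}^*b_\infty=d_{\bar A}^+b_\infty=0$.

The space of such forms has dimension eight. Indeed, the complexified operator
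is two copies of the Dirac operator on adjoint valued spinors. An $L^4$ solution
tends to zero at infinity, and so extends to a harmonic spinor on $S^4$, and
these spinors form a space of complex dimension four \cite{AHS}. A basis is
given by the four translation modes, the dilation mode and the three forms
$d_{\bar A}(\chi e_a)$. The invariant ones are spanned by
$\bar v_0,\dots,\bar v_3$. The orthogonality conditions therefore force
$b_\infty=0$.

By Rellich's theorem $\int_{r<R\la}|F_\As||b|^2\to0$ for each $R$. The integral
over $r>R\la$ is at most $CR^{-2}\|b\|_4^2$, by Lemma \ref{lembounds}(a). The
Weitzenb\"ock formula on 1-forms now gives $\|b\|_{H_1}\to0$. This proves
\eqref{gaploc}.

For general $b$ write $b=b'+\sum t_j\la v_j$ with $(b',\tilde v_j)=0$. By
\eqref{gaploc} and Lemma \ref{lembounds}(b),
\[
\|b'\|_{H_1}\le C\big(\|d_\As^*b\|_2+\|d_\As^+b\|_2+\la^2|t|\big).
\]
Pairing the decomposition with the $v_j$ and using \eqref{norms} gives
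\[
|t|\le C\la^{-1}\sum|(b,v_j)|+CL\|b'\|_{H_1}.
\]
Since $\|\la v_j\|_{H_1}\le C$, we obtain \eqref{gap1} with $d_\As^+b$ in place
of $\Pi d_\As^+b$. The difference can be absorbed on the left, because
$|(d_\As^+b,\eta)|\le C\la^2L\|b\|_2$.
\end{proof}

\subsection{The initial data}

\begin{lemma}\label{lemLS}
For $p\in\T$ there is a smooth invariant 1-form $w_p$, depending smoothly on
$p$, such that
\[
(w_p,v_j)=0\ \ (0\le j\le3),\qquad d_\As^*w_p=0,\qquad
\Pi F^+_{\As+w_p}=0,\qquad\|w_p\|_{H_1}\lesssim\la^4 .
\]
\end{lemma}
\begin{proof}
Let $V$ be the space of invariant $H_1$ 1-forms orthogonal to the $v_j$. The
operator $b\mapsto(d_\As^*b,\Pi d_\As^+b)$ maps $V$ into the invariant part of
$\xi^\perp\oplus\eta^\perp$, because $(d_\As^*b,\xi)=\la(b,v_0)$. By
\eqref{gap1} it is injective with closed range.

Suppose that $(\psi,\phi)$ is orthogonal to the range. Then
$d_\As\psi+d_\As^*\phi=\sum t_jv_j$ for some $t$, and $\psi,\phi$ are smooth.
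Pairing with the $v_j$ and using Lemma \ref{lembounds}(b) gives
$|t|\le C\la(\|\psi\|_2+\|\phi\|_2)$. On the other hand
\[
(d_\As\psi,d_\As^*\phi)=([F_\As^+,\psi],\phi)=O(\la^2)\|\psi\|_2\|\phi\|_2 ,
\]
so \eqref{gap02} gives $|t|\ge c(\|\psi\|_2+\|\phi\|_2)$. Hence $\psi=\phi=0$.
The operator is therefore invertible, and its inverse has norm at most $CL$.

It remains to solve $d_\As^*w=0$ and
$\Pi d_\As^+w=-\Pi\big(F_\As^++\frac12[w\wedge w]^+\big)$ in $V$. By
\eqref{norms} the contraction principle applies in a ball of radius
$C\la^4L^2$. Smoothness in $y$ follows from elliptic regularity, and smoothness
in $p$ from the implicit function theorem.
\end{proof}

\section{Solutions for the augmented equation}

Let $\T'=\{p\in\T:\ x\in\Omega_1\cup\Omega_3\}$. On $\Omega_j$, for $j=1,3$, we
have $\n\log f=-e^{\Phi_j}\n\Phi_j$, with $|\n\Phi_j|\le Cq^2$ and
$e^{\Phi_j}\le|\log f|$. Therefore
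\begin{equation}
|\n\log f|\lesssim1\quad\text{on }\T' .                         \label{logf}
\end{equation}

\begin{theorem}\label{thmaug}
Let $\ep$ be small, $p(0)\in\T'$ and $w(0)=w_{p(0)}$. Then \eqref{aug},
\eqref{orth} has a smooth invariant solution on a maximal interval $[0,T)$ on
which $p(t)\in\T'$. It depends continuously on $p(0)$. If $T<\infty$, then $p(t)$
converges as $t\uparrow T$ to a boundary point of $\T'$ with $\la>0$. On $[0,T)$,
\begin{align}
&\|w\|_{H_1}\le\la^{7/2},\qquad\|F_A^+\|_2\le C\la^4,\qquad
|(F_A^+,\eta)-\Psi_0|\le\la^5,                                 \label{small}\\
&\gamma_1\la'=-4\la^3f^2(1-s)(1-2s)+O(\la^8),                  \label{odela}\\
&\gamma_2x'=-2\la^4f^2(1-s)\,\n\log f+O(\la^8).                \label{odex}
\end{align}
If $p(t)$ stays in a compact subset of $\T'$, then $w(t)$ is bounded in
$C^\infty$.
\end{theorem}

\begin{remark}{\rm (Strategy)
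Decompose $F_A^+=\Psi\eta+\phi$ with $\Psi\in\R$ and $(\phi,\eta)=0$. Put
\[
Q=\|\phi\|_2^2+\la^{-4}\|\psi\|_2^2 .
\]
We will show that the inequalities
\begin{equation}
\|w\|_{H_1}\le\la^{7/2},\qquad Q\le\la^{23/2}                   \label{boot}
\end{equation}
imply \eqref{odela} and \eqref{odex}, and that they persist. Both $\phi$ and
$\psi$ satisfy heat equations with a spectral gap that is uniform in $\la$,
whereas $p$ moves very slowly. It is important that the error in \eqref{odex}
contains no power of $L$.}
\end{remark}

The proof depends on the following three lemmas. In each of them $(p,\nu,w)$ is
a smooth invariant solution which satisfies $p\in\T'$ and \eqref{boot}. Thus
$\|\phi\|_2\le\la^{23/4}$ and $\|\psi\|_2\le\la^{31/4}$. We write
$\alpha=(\alpha_0,\dots,\alpha_3)=(\nu,p_1',p_2',p_3')$.

\subsection{The equations for the scale and the center}

\begin{lemma}\label{lemmod}
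The relations \eqref{small}, \eqref{odela} and \eqref{odex} hold, and
$|\alpha|\le C\la^7$.
\end{lemma}
\begin{proof}
We have $F_A^+=F_\As^++d_\As^+w+\frac12[w\wedge w]^+$. By Lemma
\ref{lembounds}(c) and \eqref{norms},
\begin{equation}
|\Psi-\Psi_0|+|(F_A^+,\eta)-\Psi_0|
\le C\big(\la^6+\la^2L\|w\|_{H_1}+\|w\|_{H_1}^2\big)\le\la^{16/3}.
                                                              \label{Psi}
\end{equation}
Since $|\Psi_0|\le C\la^4$, this proves \eqref{small}. By \eqref{Y},
\[
\tfrac12(\Y(A),v_j)=\Psi\,(\eta,d_\As^+v_j)+(\phi,d_\As^+v_j)
+(\Psi\eta+\phi,[w\wedge v_j]).
\]
By \eqref{dv} and \eqref{logf} we have $\|d_\As^+v_j\|_2\lesssim\la^3$. So the
second term is $\lesssim\la^{35/4}$. The third is at most
\[
C\la^5\|w\|_4\|\vr^{-2}\|_{4/3}+C\|\phi\|_2\|w\|_4\|v_j\|_4\le C\la^{33/4}.
\]
For $j=2,3$, integration of \eqref{dv} against $|\eta|\le C\vr$ gives
$(\eta,d_\As^+v_j)=\la^2(\p_jf)\|\eta\|_2^2+O(\la^4)$. Together with
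\eqref{dveta}, \eqref{Psi} and \eqref{logf} this shows that
\begin{equation}
(\Y(A),v_j)=O(\la^8)+
\begin{cases}
0,&j=0,\\
4\la f(1-2s)\Psi_0,&j=1,\\
2\la^2\Psi_0\,\p_jf,&j=2,3.
\end{cases}                                                   \label{force}
\end{equation}

Let $v_0^A=\la^{-1}d_A\xi=v_0+\la^{-1}[w,\xi]$, and let $v_j^A=v_j$ for
$j\ge1$. Set $D_0=0$. Differentiate \eqref{orth} in time and insert \eqref{aug}.
The result is
\begin{equation}
\sum_{j=0}^3\alpha_j\big\{(v_j^A,v_i)-(w,D_jv_i)\big\}
=-(\Y(A),v_i)-(\psi,d_A^*v_i),\qquad0\le i\le3 .               \label{mod}
\end{equation}
By Lemma \ref{lembounds}(b) the matrix in braces is
$\gamma_i\delta_{ij}+O(\la^2)+O(\|w\|_2/\la)$, which is
$\gamma_i\delta_{ij}+O(\la^2)$. Also $\|d_A^*v_i\|_2\le C\la$, so the last term
is $O(\la^{35/4})$. The right side of \eqref{force} is $O(\la^7)$. Hence
$|\alpha|\le C\la^7$ and $\gamma_i\alpha_i=-(\Y(A),v_i)+O(\la^8)$. This gives
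\eqref{odela} and \eqref{odex}.
\end{proof}

\subsection{Energy inequalities}

\begin{lemma}\label{lemenergy}
We have
\begin{equation}
Q'+cQ\le C\la^{12}L,\qquad\|w\|_{H_1}\le C\la^4L^2 .            \label{energy}
\end{equation}
\end{lemma}
\begin{proof}
Write $\Y=\Y(A)$. Since $d_A^*\Y=0$, we have $d_\As^*\Y=-[w\lrc\Y]$. Apply
$d_\As^*$ to \eqref{aug} to find
\begin{equation}
D_t\psi=-d_\As^*d_A\psi+[w\lrc\Y]-\sum_{j=0}^3\alpha_j\,d_\As^*v_j^A
+\sum_{j=1}^3\alpha_j[v_j\lrc w].                              \label{psieq}
\end{equation}
This is the counterpart of the identity for $\psi$ in \cite[Section 5.1]{G}.
Since $(\psi,\xi)=\la(w,v_0)=0$, the estimate \eqref{gap02} applies to $\psi$.
Pair \eqref{psieq} with $\psi$. The first term on the right contributes at most
$-c\|\psi\|_{H_1}^2$, because $\|w\|_4$ is small. The second contributes at most
$C\|w\|_4\|\Y\|_2\|\psi\|_4$. The two sums contribute at most
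$C|\alpha|(\la+\la^{-1}\|w\|_{H_1})\|\psi\|_{H_1}\le C\la^8\|\psi\|_{H_1}$.
Therefore
\begin{equation}
\frac d{dt}\|\psi\|_2^2+c\|\psi\|_2^2\le C\la^{16}+C\la^7\|\Y\|_2^2 .
                                                              \label{psien}
\end{equation}

Next, \eqref{aug} gives $D_tF_A^+=-d_A^+\Y-[F_A^+,\psi+\nu\la^{-1}\xi]$. We have
$(\phi,\eta)=0$ and $[\eta,\xi]=0$, and $\phi$ is pointwise orthogonal to its
commutator with any 0-form. Hence
\[
\frac12\frac d{dt}\|\phi\|_2^2
=-(d_A^*\phi,\Y)-\Psi\big(\phi,[\eta,\psi]+D_t\eta\big).
\]
The last term is $O(\la^{17})$. Moreover $d_A^*\phi=\frac12\Y-\Psi d_A^*\eta$,
and $\Psi^2\|d_A^*\eta\|_2^2\le C\la^{12}L$ by \eqref{norms}. So the right side
is at most $-\frac14\|\Y\|_2^2+C\la^{12}L$. Since $\|w\|_4$ is small,
\eqref{gap02} holds with $d_A^*$ in place of $d_\As^*$. It gives
$\|\phi\|_2^2\le C\|\Y\|_2^2+C\la^{12}L$. Thus
\begin{equation}
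\frac d{dt}\|\phi\|_2^2+c\|\phi\|_2^2+c\|\Y\|_2^2\le C\la^{12}L .
                                                              \label{phien}
\end{equation}
Add $\la^{-4}$ times \eqref{psien} to \eqref{phien} and use
$|\la'|/\la\le C\la^6$. This gives the first inequality in \eqref{energy}.

Finally, \eqref{gap1} and \eqref{orth} give
\[
\|w\|_{H_1}\le CL\big(\|\psi\|_2+\|\phi\|_2+\|F_\As^+\|_2+\|w\|_4^2\big)
\le C\la^4L^2 .
\]
\end{proof}

\subsection{Continuation}

\begin{lemma}\label{lemH2}
If $\la$ stays bounded away from zero, then $w(t)$ is bounded in the Sobolev
space $H_2$.
\end{lemma}
\begin{proof}
Write $\n=\n^\As$, and let $C_*$ denote constants that depend on the lower bound
for $\la$. Equation \eqref{aug} has the form
\[
D_tw+\n^*\n w=N+\ell,
\]
where $N$ is a sum of contractions of $w\otimes\n w$ and $w\otimes w\otimes w$.
The term $\ell$ is an affine function of $w$ whose coefficients are bounded in
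$C^\infty$. Integration by parts gives
$\|\n w\|_4^2\le C\|w\|_4\|\n^2w\|_4$. The inequalities of Kato and Sobolev give
$\|w\|_8^2\le C\|w\|_4(\|\n w\|_4+\|w\|_4)$. Hence
\[
\|\n N\|_2\le C\|w\|_4\|\n\n^*\n w\|_2+C_*(1+\|w\|_{H_2}),
\]
with $C$ independent of $\la$. Apply $\n$ to the equation and pair with
$\n\n^*\n w$. Since $\|w\|_4$ is small, we obtain
\[
\frac d{dt}\|\n^*\n w\|_2^2+\|\n\n^*\n w\|_2^2\le C_*(1+\|w\|_{H_2}^2).
\]
The norm $\|w\|_{H_1}$ is bounded. By interpolation, the second term on the left
exceeds any given multiple of $\|w\|_{H_2}^2$, up to an additive constant. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmaug}]
For small $w$, equation \eqref{mod} determines $\alpha$ as a smooth function of
$p$ and $w\in H_1$. Here $(\Y(A),v_i)$ is to be read as $2(F_A^+,d_A^+v_i)$.
Insert this function into \eqref{aug}, and trivialize the family of bundles
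equivariantly over the parameter space. We obtain an ordinary differential
equation for $p$, coupled to a semilinear parabolic equation for $w$ whose
principal part is the Laplacian. The nonlinearity is a smooth map from $H_2$ to
$H_{1/2}$. Standard theory \cite{He} gives local existence and uniqueness in the
space of invariant $H_2$ forms, together with smoothness and continuous
dependence. The solution continues as long as $w$ is bounded in $H_2$ and
\eqref{mod} remains uniformly solvable. By the choice of $\alpha$, the
conditions \eqref{orth} are preserved.

At $t=0$ we have $Q=0$, and \eqref{boot} holds strictly by Lemma \ref{lemLS}. By
\eqref{energy} the first inequality in \eqref{boot} cannot become an equality.
Nor can the second, because at a first time of equality \eqref{energy} would
give $(\la^{-23/2}Q)'<0$. So \eqref{boot} holds as long as $p\in\T'$, and Lemma
\ref{lemmod} applies.

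Since $|p'|\le C\la^7$, the scale $\la$ stays away from zero on bounded time
intervals, and $p(t)$ has a limit at any finite endpoint. Lemma \ref{lemH2}
shows that the solution continues unless this limit lies outside $\T'$. The last
assertion follows from Lemma \ref{lemH2} and parabolic smoothing.
\end{proof}

\section{Proofs of the main theorems}\label{secmain}

\subsection{Solutions that stay on the ridge}

\begin{lemma}\label{lemshoot}
Let $j\in\{1,3\}$, and let $x_0\in\Omega_j$ with $q(x_0)$ sufficiently large. If
$j=3$, assume that $\Phi_3$ has a local maximum at $x_0$. Let $W$ be the
component of $\{\Phi_j>\Phi_j(x_0)-1\}$ that contains $x_0$. Then some solution
in Theorem \ref{thmaug} with $x(0)=x_0$ exists for all time and satisfies
\[
x(t)\in W,\qquad1/4\le s(t)\le3/4 .
\]
If $j=1$, then in addition $\frac d{dt}\Phi_1(x(t))\ge cf(x(t))^4$.
\end{lemma}
\begin{proof}
As long as $1/4\le s\le3/4$, equation \eqref{odex} reads
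$x'=\Lambda\,(e^{\Phi_j}\n\Phi_j+O(1))$, where $\Lambda$ is comparable to $f^4$.
Hence
\begin{equation}
\frac d{dt}\Phi_j(x(t))
=\Lambda\big(e^{\Phi_j}|\n\Phi_j|^2+O(|\n\Phi_j|)\big).         \label{dPhi}
\end{equation}
On $W$ both $q$ and $\Phi_j$ are large, since $|\Phi_j-q|\le5$. We have
$\p_q\Phi_1+\p_\vartheta\Phi_1=1$, so $|\n\Phi_1|\ge c$ everywhere. This gives
the last assertion.

For $j=3$, the function $q+5\sin q$ falls by more than $10-\pi$ from a local
maximum to each adjacent local minimum. So $W$ is a relatively compact annulus
in $\Omega_3$, and by periodicity $|\n\Phi_3|\ge c$ on $\p W$.

In both cases \eqref{dPhi} prevents $x(t)$ from reaching the level set
$\{\Phi_j=\Phi_j(x_0)-1\}$. It also cannot reach the circle $|\zeta|=R_j$ in
finite time, since $f$ is comparable to $\la^2$. Thus the solution continues
with $x(t)\in W$ until $s$ leaves $[1/4,3/4]$.

By \eqref{odela}, \eqref{odex} and \eqref{logf},
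\[
\frac d{dt}\log s=-\frac8{\gamma_1}\la^2f^2(1-s)(1-2s)+O(\la^7).
\]
This is strictly negative at $s=1/4$ and strictly positive at $s=3/4$. Fix
$x(0)=x_0$ and let $s(0)$ range over $[1/4,3/4]$. By continuous dependence, the
set of values for which $s$ first leaves through $1/4$ is relatively open. So is
the set for which it first leaves through $3/4$. These sets are disjoint, and
each contains an endpoint. Some value therefore belongs to neither.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take the solution of Lemma \ref{lemshoot} with $j=1$, and let
$Z=\{|\zeta|=R_1\}\subset\Sigma$. By Proposition \ref{proprec}, $A(t)$ is gauge
equivalent to a smooth solution of \eqref{ymh} on $[0,\infty)$.

Along $x(t)$ the function $\Phi_1$ increases. It tends to infinity, because its
derivative is at least $cf^4$ and $f=\ep\exp(-e^{\Phi_1})$. Hence $q\to\infty$
and $\la\to0$. By \eqref{small}, $\|F_A-F_\As\|_2\to0$. Therefore
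$|F_{A(t)}|^2\,d{\rm vol}-16\pi^2\delta_{x(t)}\to0$ weakly, and the limit points
of $x(t)$ lie in $Z$.

It remains to show that every point of $Z$ occurs. Choose a continuous branch of
$\vartheta(t)$ and put $\varphi=q-\vartheta$. Then
\[
\Phi_1=\vartheta+\varphi+5\sin\varphi .
\]
If $\varphi$ is bounded above, then $\vartheta\to\infty$ and we are done.
Otherwise there are arbitrarily late times $t_1<t_2$ with
$\varphi(t_1)=2\pi m+\pi/2$ and $\varphi(t_2)=2\pi m+3\pi/2$ for some integer
$m$. Since $\Phi_1$ increases,
\[
\vartheta(t_2)-\vartheta(t_1)\ge10-\pi>2\pi .
\]
So every angle is attained at arbitrarily late times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take a solution of Lemma \ref{lemshoot} with $j=3$. Then $p(t)$ stays in a
compact subset of $\T'$, so $w(t)$ is bounded in $C^\infty$. The energy identity
for \eqref{ymh} gives $\int_0^\infty\|\Y(A)\|_2^2\,dt<\infty$. Hence $A(t)$
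converges smoothly, along some sequence of times, to a Yang-Mills connection
$A_\infty$. Since $\Psi_0\ge c\la^4$ for $1/4\le s\le3/4$, \eqref{small} shows
that
\[
0<\|F_{A_\infty}^+\|_2\le C\sup_Wf^2 .
\]
The right side tends to zero as $x_0$ runs through local maxima of $\Phi_3$ with
$q(x_0)\to\infty$.
\end{proof}

\subsection{A component of infinite diameter}

Let $S=\{x\in N_2:\ \sin(q-\vartheta)>0\}$. This is the part of $N_2$ on which
$f>0$. It is a connected strip, on which $\vartheta$ has a continuous branch
with $0<q-\vartheta<\pi$. This branch is unbounded, so $S$ has infinite diameter
in its intrinsic Euclidean metric.

For $p\in\T$ with $x\in S$ let $A_p=\As+w_p$, as in Lemma \ref{lemLS}. Then
$F_{A_p}^+=\Psi(p)\eta$ for a smooth function $\Psi$. We will not use
\eqref{logf} in this subsection. The proof of Theorem \ref{thmB} depends on the
following two lemmas.

\begin{lemma}\label{lemzero}
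The zero set of $\Psi$ is the graph of a smooth function $\la(x)$ on $S$. On
this graph $s=1+O(\la)$, $\ |\n\la|\le C/\la$ and
$\|D_jw_p\|_{H_1}\lesssim\la^3$.
\end{lemma}
\begin{proof}
The first inequality in \eqref{Psi} gives $|\Psi-\Psi_0|\lesssim\la^6$. So, for
each $x\in S$, $\Psi$ is positive at $s=1/2$ and negative at $s=2$, and all of
its zeros have $s=1+O(\la)$. At a zero put $A=A_p$, $w=w_p$ and $b=D_jw_p$.
Differentiation of the equations in Lemma \ref{lemLS} gives
\[
d_\As^*b=-[v_j\lrc w],\qquad(b,v_i)=-(w,D_jv_i),\qquad
d_A^+(v_j+b)=(\p_j\Psi)\,\eta .
\]
We have $\|v_j\|_4\|w\|_4\lesssim\la^3$ and
$|(w,D_jv_i)|\le C\|w\|_4\|\vr^{-3}\|_{4/3}\lesssim\la^4$. Also
$\|\Pi d_\As^+v_j\|_2\lesssim\la^3$ by \eqref{dv}. Hence \eqref{gap1} gives
$\|b\|_{H_1}\lesssim\la^3$.

Pair the third equation with $\eta$. Since $|(b,d_A^*\eta)|\lesssim\la^5$ and
$|(\eta,[w\wedge v_j])|\lesssim\la^5$, we find
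\[
\big|\,\|\eta\|_2^2\,\p_j\Psi-(\eta,d_\As^+v_j)\big|\lesssim\la^5 .
\]
By \eqref{dv} and \eqref{dveta}, it follows that $\p_\la\Psi\le-c\la^3$ and
$|\n_x\Psi|\le C\la^2$ at every zero. So there is exactly one zero over each
$x$, and the implicit function theorem completes the proof.
\end{proof}

\begin{lemma}\label{lemreg}
If $\Psi(p)=0$, then $A=A_p$ defines a regular point of $\M$.
\end{lemma}
\begin{proof}
A reducible anti-self-dual connection on $P$ has as its curvature a harmonic
form of fixed $L^2$ norm. Such forms are uniformly bounded, whereas $F_A$ is
concentrated. So $A$ is irreducible.

Let $\gamma=\sum t_a\eta_a+\phi$ be a self-dual form with $d_A^*\gamma=0$, where
$\phi$ is orthogonal to the $\eta_a$. By \eqref{gap02} and \eqref{norms},
$\|\phi\|_2\lesssim\la^2|t|$. We must show that $t=0$. We may treat the
invariant and anti-invariant parts of $\gamma$ separately.

If $\gamma$ is invariant, then $t_2=t_3=0$. By the estimates in the preceding
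proof, $|(\eta,d_A^+v_1)|\ge c\la^3$ and $\|d_A^+v_1\|_2\lesssim\la^3$. The
equation $(\gamma,d_A^+v_1)=0$ therefore forces $t_1=0$.

If $\gamma$ is anti-invariant, then $t_1=0$. For $i=2,3$ let
$Y=\kappa\,\p/\p y^i$ and $v=\iota_YF_A$. By the Bianchi identity $d_Av$ is the
covariant Lie derivative of $F_A$. Since $F_A^+=0$ and
$|\mathcal L_Yg|\le Cr^4$, we have $|d_A^+v|\le Cr^4|F_A|$. Also
$\|F_A-F_\As\|_2\lesssim\la^4$. Hence $\|d_A^+v\|_2\le C\la^2$.

Let $\beta=\mathcal L_Y\om$. This form is closed, and $|\beta^-|\le Cr^4$.
Differentiation of the identity $\om\wedge F_A=0$ gives
\[
(\eta_a,d_A^+v)=-\int_M\beta^-\wedge\langle\xi_a,F_A\rangle .
\]
By \eqref{FA}, $\chi F_\As=\la^2dG+O(\la^4r^{-6})$. For $a=2,3$ the form $dG^a$
is anti-self-dual. So \eqref{stokes} gives
\[
\big|(\eta_a,d_A^+v)+2\pi^2\la^2\langle\theta_a,\beta(x)\rangle\big|
\lesssim\la^4,\qquad a=2,3 .
\]
By \eqref{om0} the matrix $\langle\theta_a,\p\om/\p y^i\rangle(x)$, with
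$a,i\in\{2,3\}$, is $\pm{\rm diag}(2,-2)+o(1)$ as $\ep\to0$. Since
$|(\phi,d_A^+v)|\lesssim\la^4|t|$, the two equations $(\gamma,d_A^+v)=0$ force
$t_2=t_3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Define $J:S\to\M$ by $J(x)=[A_{(\la(x),x)}]$. By Lemma \ref{lemreg} this is a
smooth map into the two dimensional manifold of regular points. Choose smooth
functions $\varphi_2,\varphi_3$ on $M$ which are equal to $y^0,y^1$ on the balls
$\{r<2r_1\}$. The functions
\[
m_j(A)=\int_M\varphi_j|F_A|^2,\qquad j=2,3,
\]
are gauge invariant. At an anti-self-dual connection we have
$dm_j(b)=-2(b,\iota_{\n\varphi_j}F_A)$. Hence $|dm_j|\le C$ in the $L^2$ metric
of $\M$.

By \eqref{defv}, $\|\iota_{\n\varphi_j}F_A+v_j\|_2\le C\la^2$. The derivative of
$J$ is represented by $\sum_i(v_i+D_iw_p)\,dp_i$. Lemmas \ref{lembounds}(b) and
\ref{lemzero} therefore give
\[
d(m_j\circ J)=2\gamma_2\,dp_j+O(\la^2)\big(|dx|+|d\la|\big)
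=2\gamma_2\,dp_j+O(\la)|dx| .
\]
It follows that $J$ is a local diffeomorphism, and that the pullback of the
$L^2$ metric is at least $c|dx|^2$.

If $x$ leaves every compact subset of $S$, then $f(x)\to0$, so $\la(x)\to0$ and
the curvature concentrates. Hence $J$ is proper. Its image $\M_0$ is therefore
open and closed in $\M$, and $J:S\to\M_0$ is a finite covering of a connected
component.

Suppose that $\M_0$ had finite diameter. By lifting paths, every point of $S$
would lie within a bounded intrinsic distance of one fixed finite fiber of $J$.
This is impossible, because $S$ is connected and has infinite diameter.
\end{proof}

\section{Bibliography}

\begingroup
\renewcommand{\section}[2]{}
\begin{thebibliography}{99}

\bibitem{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, \emph{Self-duality
in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A
\textbf{362} (1978), 425--461.

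\bibitem{CH} C. H. Chan and M.-C. Hong, \emph{Uniqueness of the weak solutions
of the Yang-Mills flow in four dimensions}, arXiv:2610.38134.

\bibitem{DW1} G. Daskalopoulos and R. Wentworth, \emph{Convergence properties of
the Yang-Mills flow on K\"ahler surfaces}, J. Reine Angew. Math. \textbf{575}
(2004), 69--99.

\bibitem{DW2} G. Daskalopoulos and R. Wentworth, \emph{On the blow-up set of the
Yang-Mills flow on K\"ahler surfaces}, Math. Z. \textbf{256} (2007), 301--310.

\bibitem{DaW} A. Dayaprema and A. Waldron, \emph{Convergence of the Yang-Mills
flow on ALE gravitational instantons}, arXiv:2605.10814.

\bibitem{Do85} S. K. Donaldson, \emph{Anti self-dual Yang-Mills connections over
complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc.
\textbf{50} (1985), 1--26.

\bibitem{Do86} S. K. Donaldson, \emph{Connections, cohomology and the
intersection forms of 4-manifolds}, J. Differential Geom. \textbf{24} (1986),
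275--341.

\bibitem{Do89} S. K. Donaldson, \emph{Compactification and completion of
Yang-Mills moduli spaces}, in Differential Geometry (Pe\~n\'iscola, 1988),
Lecture Notes in Math. 1410, Springer, 145--160.

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of
four-manifolds}, Oxford University Press, 1990.

\bibitem{F95} P. M. N. Feehan, \emph{Geometry of the ends of the moduli space of
anti-self-dual connections}, J. Differential Geom. \textbf{42} (1995), 465--553.

\bibitem{F14} P. M. N. Feehan, \emph{Global existence and convergence of
solutions to gradient systems and applications to Yang-Mills gradient flow},
arXiv:1409.1525.

\bibitem{F16} P. M. N. Feehan, \emph{Energy gap for Yang-Mills connections, I:
four-dimensional closed Riemannian manifolds}, Adv. Math. \textbf{296} (2016),
55--84.

\bibitem{GP1} D. Groisser and T. H. Parker, \emph{The Riemannian geometry of the
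Yang-Mills moduli space}, Comm. Math. Phys. \textbf{112} (1987), 663--689.

\bibitem{GP2} D. Groisser and T. H. Parker, \emph{The geometry of the Yang-Mills
moduli space for definite manifolds}, J. Differential Geom. \textbf{29} (1989),
499--544.

\bibitem{G} L. Gross, \emph{Stability of the Yang-Mills heat equation for finite
action}, arXiv preprint, November 2017.

\bibitem{He} D. Henry, \emph{Geometric theory of semilinear parabolic
equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{JNR} R. Jackiw, C. Nohl and C. Rebbi, \emph{Conformal properties of
pseudoparticle configurations}, Phys. Rev. D \textbf{15} (1977), 1642--1646.

\bibitem{PM} J. Palis and W. de Melo, \emph{Geometric theory of dynamical
systems}, Springer, 1982.

\bibitem{Ra} J. R{\aa}de, \emph{On the Yang-Mills heat equation in two and three
dimensions}, J. Reine Angew. Math. \textbf{431} (1992), 123--163.

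\bibitem{RS} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the
1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math.
\textbf{66} (2013), 414--480.

\bibitem{Sa} L. Sadun, \emph{Continuum regularized Yang-Mills theory}, Ph.D.
thesis, University of California, Berkeley, 1987.

\bibitem{Sc} A. Schlatter, \emph{Long-time behaviour of the Yang-Mills flow in
four dimensions}, Ann. Global Anal. Geom. \textbf{15} (1997), 1--25.

\bibitem{St} M. Struwe, \emph{The Yang-Mills flow in four dimensions}, Calc.
Var. Partial Differential Equations \textbf{2} (1994), 123--150.

\bibitem{Ta} C. H. Taubes, \emph{Self-dual connections on 4-manifolds with
indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984),
517--560.

\bibitem{To} P. M. Topping, \emph{Rigidity in the harmonic map heat flow},
J. Differential Geom. \textbf{45} (1997), 593--610.

\bibitem{Tr} G. Tribe, \emph{Ruling out infinite-time bubbling under
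$SO(4)$-equivariant Yang-Mills flow on $\mathbb S^4\times SU(2)$},
arXiv:2610.13392.

\bibitem{W16} A. Waldron, \emph{Instantons and singularities in the Yang-Mills
flow}, Calc. Var. Partial Differential Equations \textbf{55} (2016), article 113.

\bibitem{W19} A. Waldron, \emph{Long-time existence for Yang-Mills flow},
Invent. Math. \textbf{217} (2019), 1069--1147.

\bibitem{WY} A. Waldron and H. Yin, \emph{The Yang-Mills equation near
instanton-anti-instanton configurations}, arXiv:2604.15200.

\bibitem{Z} D. Zwanziger, \emph{Covariant quantization of gauge fields without
Gribov ambiguity}, Nuclear Phys. B \textbf{192} (1981), 259--269.

\end{thebibliography}
\endgroup

\end{document}
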